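\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\np}{\nabla_{\!\perp}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

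\title{Gyrokinetic limit in toroidal geometry for the\\ Vlasov-Maxwell-Landau system with Coulomb potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
This paper derives the nonlinear electromagnetic gyrokinetic equations of Frieman and Chen from the three-dimensional Vlasov-Maxwell-Landau (VML) system. The background is a local Maxwellian of arbitrary amplitude, confined by a magnetic field that may be curved and sheared. We prove that the gyrokinetic system is locally solvable. We then prove that, as long as its solution stays smooth, it describes the fluctuations of exact nonnegative solutions of the VML system with relative error $O(\delta)$, where $\delta$ is the normalized Larmor radius. There are two difficulties: the coupling to the undamped electromagnetic field has size $\delta^{-1}$, and the limit equations lose a velocity weight at top order. We treat the first with a corrected local Maxwellian weight that has a polynomial floor, and the second with a viscous approximation whose bounds grow more slowly than any power of the inverse viscosity.
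\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model and previous results}
Consider finitely many species $s$, with masses $m_s>0$ and charges $q_s\ne0$, governed by the VML system
\begin{equation}\label{VML}
\left\{\begin{aligned}
&\p_tF_s+v\cdot\nabla_xF_s+\frac{Z_s}{\delta}(E+v\times B)\cdot\nabla_vF_s=\frac1\epsilon Q_s(F,F),\qquad Z_s=\frac{q_s}{m_s},\\
&\p_tE-\curl B=-\delta^{-1}J(F)-j_{\rm ext},\qquad \dv E=\delta^{-1}\sigma(F),\\
&\p_tB+\curl E=0,\qquad \dv B=0.
\end{aligned}\right.
\end{equation}
Here $x\in\T^3$, $v\in\R^3$, $(\sigma,J)(F)=\sum_sq_s\int(1,v)F_s\,dv$, and $j_{\rm ext}(x)$ is a given current, possibly zero. The Knudsen number $\epsilon$ and the parameter $\delta$ are the mean free path and the Larmor radius in macroscopic units. The collision operator is Landau's, with Coulomb potential:
\begin{equation}\label{Q}
Q_s(G,F)=\sum_{s'}\frac{q_s^2q_{s'}^2}{m_s}\nabla_v\cdot\Big(\frac{a[G_{s'}]\nabla_vF_s}{m_s}-\frac{F_s\dv_va[G_{s'}]}{m_{s'}}\Big),
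\qquad a[G]=\frac{|v|^2\mathbb I-v\otimes v}{|v|^3}*G .
\end{equation}

Global solutions of the VML system near a constant Maxwellian were constructed in \cite{Duan}. Near a non-constant Maxwellian, the theory has followed the hydrodynamic limits of the Boltzmann and Landau equations \cite{Caf,DYY}, with $\epsilon\to0$ and $\delta=1$. Lei, Liu, Xiao and Zhao \cite{LLXZ} obtained the Euler-Maxwell system in this way. Wang, Xu, Yang and Zhong \cite{WXYZ}, whose paper is our starting point, obtained weak planar rarefaction waves for two species. In both works the local Maxwellian is close to a constant one and the coupling to the field is bounded. In \cite{WXYZ} the field vanishes in the limit, and its lack of dissipation is identified as an obstacle to going further.

In a magnetically confined plasma the small parameter is $\delta$, and it is the field that holds a non-constant Maxwellian in place. The transport of particles and heat is then attributed mainly to fluctuations of amplitude $\delta$ and perpendicular wavelength $\delta$. Their equations were derived formally by Frieman and Chen \cite{FC}. This \emph{gyrokinetic} system is the standard model of turbulence in fusion devices \cite{BH,Abel} and is also used for space plasmas \cite{Sch}.

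The rigorous theory of strong magnetic fields covers simpler situations. For the Vlasov-Poisson system in a constant external field, Golse and Saint-Raymond \cite{GSR} studied the guiding-center limit. Finite Larmor radius limits, which are the closest to our result, were obtained by Fr\'enod and Sonnendr\"ucker \cite{FS}, Bostan \cite{Bos} and Han-Kwan \cite{HK}. Possanner \cite{Pos} proved error bounds in general geometry for prescribed fields, and the gyroaverage of the Landau operator was computed in \cite{BC}. Recently the Hasegawa-Mima equation was derived from a fluid model \cite{BFT}. We know of no earlier rigorous derivation of the nonlinear electromagnetic gyrokinetic system from a self-consistent kinetic model, even for a uniform background. We give one here, including curvature, magnetic shear, density and temperature gradients, and Coulomb collisions.

\subsection{Equilibrium and fast variables}
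Fix $\epsilon>0$. An \emph{equilibrium} consists of smooth functions $n_s,\theta>0$ and smooth divergence-free fields $B_0,j_0$ on $\T^3$ with
\begin{equation}\label{equil}
|B_0|>0,\qquad \sum_sq_sn_s=0,\qquad B_0\cdot\nabla n_s=B_0\cdot\nabla\theta=0,\qquad j_0\times B_0=\nabla\sum_sn_s\theta .
\end{equation}
The external current is $j_{\rm ext}=\curl B_0-j_0$. Set
\[
M_s=n_s\Big(\frac{m_s}{2\pi\theta}\Big)^{3/2}e^{-\frac{m_s|v|^2}{2\theta}},\qquad \ell=\frac{B_0}{|B_0|},\qquad \Omega_s=Z_s|B_0|,\qquad \rho_s=\frac{\ell\times v}{\Omega_s}.
\]
We write $v=v_\parallel\ell+v_\perp$ and $Lf=Q(M,f)+Q(f,M)$, and we often drop the index $s$.

The fluctuations live in a region of nested flux surfaces. This is an open subset of $\T^3$ with coordinates $(r,z_1,z_2)\in I\times(\R/2\pi\mathbb Z)^2$ in which
\begin{equation}\label{straight}
B_0\ \text{ is parallel to }\ \p_{z_1}+\frac{\varsigma r}{2\pi}\p_{z_2},\qquad \varsigma\in\{0,1\}.
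\end{equation}
Here $I$ is an interval; if $\varsigma=0$ it may also be $\R/2\pi\mathbb Z$. The case $\varsigma=0$ is that of closed field lines. The case $\varsigma=1$ covers all straight-field-line coordinates with nonzero shear, as in a tokamak or a stellarator: one takes $r$ to be $2\pi$ times the safety factor. Examples with $j_{\rm ext}=0$ include the uniform plasma, planar layers $B_0=(0,B_2(x_1),B_3(x_1))$, and screw pinches.

The functions $Y=(r,\,z_2-\varsigma rz_1/2\pi)$ label the field lines: $B_0\cdot\nabla Y=0$. Introduce fast variables $y\in(\R/2\pi\mathbb Z)^2$, and let $\mathfrak N$ be the closed four-manifold of points $(z,y)$, with $z_1\in\R$, modulo
\begin{equation}\label{twist}
(z_1,z_2,y_1,y_2)\sim(z_1+2\pi,z_2,y_1,y_2-\varsigma y_1).
\end{equation}
This is the twist-and-shift condition of \cite{BCH}. We always take $\delta^{-1}\in\mathbb N$. Then the substitution $y=Y(x)/\delta$ turns a function on $I\times\mathfrak N$ into a single-valued function of $x$. Below, $\nabla_x$ is taken at fixed $y$, and
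\[
\np=\nabla Y_1\,\p_{y_1}+\nabla Y_2\,\p_{y_2},\qquad \Delta_\perp=\np\cdot\np .
\]
Both $\nabla_x$ and $\np$ respect \eqref{twist}, and $\ell\cdot\np=0$.

A \emph{profile} is a smooth function $f=\bar f+f'$ of $(t,x,y,v)$. Its mean part $\bar f$ is independent of $y$ and defined for all $x\in\T^3$. Its oscillating part $f'$ is defined on $I\times\mathfrak N$, has zero average in $y$, and vanishes for $r$ outside a fixed compact subset of $I$.

\subsection{The gyrokinetic equations}
A function is \emph{gyrotropic} if it is invariant under the rotations $R_\vartheta$ of $v$ about $\ell(x)$. The guiding-center shift and the gyroaverage are
\[
h^\sharp(y,v)=h(y-\rho\cdot\nabla Y,v),\qquad
\av g(y,v)=\frac1{2\pi}\int_0^{2\pi}g\big(y+\rho(R_\vartheta v)\cdot\nabla Y,R_\vartheta v\big)\,d\vartheta .
\]
For a gyrotropic function $h(x,y,|v|,v_\parallel)$, streaming along the field at fixed energy and magnetic moment is given by
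\[
\sS h=v_\parallel\,\ell\cdot\nabla_xh+\tfrac12|v_\perp|^2(\dv\ell)\,\p_{v_\parallel}h .
\]
The gyrokinetic system for a gyrotropic oscillating profile $h=(h_s)$ reads
\begin{equation}\label{GK}
\left\{\begin{aligned}
&\p_t\Big(h-\frac{q\chi}\theta M\Big)+\sS h+(V_D+V_\chi)\cdot\np h+V_\chi\cdot\nabla_xM=\frac1\epsilon\av{Lh^\sharp},\\
&(-\Delta_\perp+\Lambda)\phi=\sigma(h^\sharp),\qquad -\Delta_\perp A=J(h^\sharp),\qquad \Lambda=\sum_s\frac{q_s^2n_s}\theta ,
\end{aligned}\right.
\end{equation}
where $\phi,A$ have zero average in $y$, and
\[
\chi=\av{\phi-v\cdot A},\qquad V_\chi=\frac{\ell\times\np\chi}{|B_0|},\qquad
V_D=\frac{\ell}{\Omega}\times\Big(v_\parallel^2\,\ell\cdot\nabla\ell+\frac{|v_\perp|^2}2\nabla\ln|B_0|\Big).
\]
For an axisymmetric equilibrium and $h$ independent of $z_2$, this is the usual flux-tube model on each surface $r={\rm const}$.

\subsection{Notations and main results}
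Constants, including those implied by $\lesssim$, do not depend on $\delta$. The symbol $\jv$ always means $(1+|v|^2)^{1/2}$, and $|f|_k=\|\jv^kf\|_{L^2_v}$. A profile belongs to $\cS$ if each of its derivatives is $O(\sqrt M e^{-\lambda|v|})$ for every $\lambda$. It belongs to $\cG\subset\cS$ if each derivative is $O(M^p)$ for every $p<1$. For components that do not depend on $v$, both conditions just mean smoothness. For $w=(F,E,B)$, a function of $(t,x,v)$, put
\[
\|w\|_{l,k}=\|\jv^kF\|_{H^l_xL^2_v}+\|(E,B)\|_{H^l_x},\qquad
\tn w_{l,k}=\sup_{[0,T]}\|w\|_{l,k}+\Big(\int_0^T\|\nabla_vF\|_{l,k-2}^2\,dt\Big)^{1/2}.
\]
Initial data are \emph{admissible} if $F\ge0$ and the two divergence constraints in \eqref{VML} hold.

\begin{thm}\label{T1}
For every gyrotropic oscillating $h^{\rm in}\in\cS$ there is $T>0$ such that \eqref{GK} has a unique solution $h\in\cS$ on $[0,T]$ with $h(0)=h^{\rm in}$.
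\end{thm}

\begin{thm}\label{T2}
Assume \eqref{equil} and \eqref{straight}. There are mean profiles $\bar f_0\in\cS$, $\bar u$ and $\bar b_0$, determined by the equilibrium alone, with the following property. Let $h\in\cS$ be any solution of \eqref{GK} on an interval $[0,T]$, with $h(0)\in\cG$. Put $\xi=\int_0^t\bar u\,dt'$ and
\begin{equation}\label{lead}
f_0=\bar f_0+h^\sharp-\frac{q\phi}\theta M,\qquad e_0=B_0\times\bar u-\np\phi,\qquad b_0=\bar b_0+\np\times A,
\end{equation}
with the oscillating terms evaluated at $y=Y/\delta-\xi\cdot\nabla Y$. Let $N\ge15$ and $k\ge10$. Then for all sufficiently large $\delta^{-1}\in\mathbb N$ there is an approximate solution $W^a$ of \eqref{VML} such that:
\begin{enumerate}
\item[(i)] There exist admissible data with $\|W^{\rm in}-W^a(0)\|_{3,k+12}\le\delta^N$.
\item[(ii)] For all such data, \eqref{VML} has a unique solution $W=(F,E,B)$ on $[0,T]$ with $\tn W_{3,k}<\infty$. It satisfies $F\ge0$, $\tn{W-W^a}_{3,k}\le C\delta^{N-11}$, and
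\begin{equation}\label{rate}
\sup_{[0,T]\times\T^3}\Big\{\Big|\frac{F-M}\delta-f_0\Big|_k+\Big|\frac E\delta-e_0\Big|+\Big|\frac{B-B_0}\delta-b_0\Big|\Big\}\le C\delta .
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
No smallness is assumed on $h$, on the variation of $n_s,\theta,B_0$, or on the ratio of thermal to magnetic pressure. The mean profiles consist of the diamagnetic correction \eqref{fstar} and the solution of the linear drift-kinetic equation \eqref{mean0}. They vanish for a uniform plasma. Their only effect on the leading fluctuation is to displace the field lines by $\delta\xi$.

The theorem has the usual limitations of a Hilbert expansion: the data are prepared to high order, and $T$ does not depend on $\delta$. Thus it covers the nonlinear time of the fluctuations, but not the transport time $\delta^{-2}$. The masses, the Knudsen number and the speed of light are fixed, so the Debye term $-\Delta_\perp\phi$ is kept. Boundaries and sonic rotation are not treated.
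\end{rem}

\begin{rem}[Two difficulties and the strategy]
\textbf{1.} The particle and field energies exchange terms of size $\delta^{-1}$, which cancel for the weight $1/M$. A global Maxwellian weight leaves a mismatch. This is the term singled out in \cite{WXYZ}, and here it would be multiplied by $\delta^{-1}$. The weight $1/M$, on the other hand, produces a factor $\jv^3$ that Coulomb collisions cannot absorb. We use the reciprocal of
\begin{equation}\label{mu}
\mu=M-\delta\rho\cdot\nabla_xM+\delta^2\jv^{-2k}.
\end{equation}
The second term cancels the cubic factor, and the third cuts the remaining linear factor down to $|\ln\delta|^{1/2}$. Both are small enough to preserve the cancellation.

\textbf{2.} Where $\ell$ varies, differentiating $v_\parallel\ell\cdot\nabla_x$ costs a velocity weight. A weighted estimate of the limit equations in turn costs a derivative of the fields. We break this cycle with a viscosity $\nu$. Since all exponential moments are available, the bounds grow like $\nu^{-o(1)}$, and this is enough for the viscous solutions to converge.

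The other ingredients are borrowed. Combining a long expansion with a lossy stability estimate goes back to Caflisch \cite{Caf}, and the profile hierarchy follows nonlinear geometric optics \cite{JMR}. Lemma \ref{Lav} is a version of the formal computation in \cite{FC,Abel}. Identity \eqref{GRE} is of the general relative entropy type \cite{MMP}. For polynomial weights see \cite{CM,DL}, and for weights that decrease with the order of differentiation see \cite{Guo12}. The comparison of successive regularizations is in the spirit of \cite{BS}.
\end{rem}

Section 2 sets up the expansion and the remainder, and Sections 3 and 4 estimate the remainder. Section 5 solves the limit equations and proves Theorem \ref{T1}. Section 6 constructs the expansion, and Section 7 proves Theorem \ref{T2}. The bounds on $Q$ are in the Appendix.

\section{Reformulation and a priori estimate}

\subsection{Scaling and reformulation}
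Write $(F,E,B)=(M+\delta f,\ \delta e,\ B_0+\delta b)$, where $f,e,b$ are profiles evaluated at $y=Y/\delta$. The physical gradient becomes $\delta^{-1}\nabla_\delta$, where $\nabla_\delta=\np+\delta\nabla_x$ has commuting components. With $K=e+v\times b$, the kinetic equation follows from
\begin{equation}\label{two}
\frac1\delta\Big(\sG f+v\cdot\nabla_xM-\frac q\theta e\cdot vM\Big)+(\p_t+v\cdot\nabla_x)f+ZK\cdot\nabla_vf=\frac1\epsilon\big(Lf+\delta Q(f,f)\big),
\end{equation}
where $\sG=v\cdot\np+Z(v\times B_0)\cdot\nabla_v$ generates the gyration. Note that $\sG\rho=v_\perp$. For the mean fields we impose
\begin{equation}\label{meanM}
\p_t\bar e-\curl\bar b+\frac{J(\bar f)-j_0}\delta=0,\qquad \p_t\bar b+\curl\bar e=0,\qquad \sigma(\bar f)=\delta\dv\bar e,\qquad\dv\bar b=0.
\end{equation}
For the oscillating fields we use potentials. With $\Box=\delta^2\p_t^2-\nabla_\delta\cdot\nabla_\delta$, we impose
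\begin{equation}\label{oscM}
e'=-\nabla_\delta\phi-\delta\p_tA,\qquad b'=\nabla_\delta\times A,\qquad \Box(\phi,A)=(\sigma,J)(f'),\qquad \delta\p_t\phi+\nabla_\delta\cdot A=0 .
\end{equation}
Equations \eqref{two}--\eqref{oscM} imply \eqref{VML}.

\begin{prop}\label{Pexp}
Under the assumptions of Theorem \ref{T2}, the system \eqref{two}--\eqref{oscM} has a solution in formal power series of $\delta$. Its coefficients lie in $\cS$ on $[0,T]$ and in $\cG$ at $t=0$. Its leading term is \eqref{lead}, with the oscillating terms evaluated at $y-\xi\cdot\nabla Y$.
\end{prop}

This is proved in Section 6. Truncate the series for $f,\phi,A,\bar e,\bar b$ after the power $\delta^{N+3}$, define $e',b'$ by \eqref{oscM}, and set $y=Y/\delta$. This defines $W^a=(F^a,E^a,B^a)$. Faraday's law and $\dv B^a=0$ hold exactly. The other equations of \eqref{VML} hold up to profiles of size $\delta^{N+4}$ in $\cS$, hence up to $O(\delta^{N+1})$ in every norm $\|\cdot\|_{3,k}$. Moreover, for all $\alpha,\beta,\lambda$,
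\begin{equation}\label{Wa}
|\p_x^\alpha\p_v^\beta(F^a-M)|\lesssim\delta^{1-|\alpha|}\sqrt Me^{-\lambda|v|},\qquad |\p_x^\alpha(E^a,B^a-B_0)|\lesssim\delta^{1-|\alpha|}.
\end{equation}

\subsection{A priori estimate}
Let $(F,E,B)=W^a+\hat w$ be given, with
\begin{equation}\label{ball}
\sup_{[0,T]}\|\hat w\|_{3,5}\le\delta ,
\end{equation}
and put $\cT=\p_t+v\cdot\nabla_x+\delta^{-1}Z(E+v\times B)\cdot\nabla_v-\epsilon^{-1}Q(F,\cdot)$. Consider the linear system for $w=(\tilde F,\tilde E,\tilde B)$:
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\cT\tilde F+\delta^{-1}Z(\tilde E+v\times\tilde B)\cdot\nabla_vF^a-\epsilon^{-1}Q(\tilde F,F^a)=S_F+\nabla_v\cdot\Sigma,\\
&\p_t\tilde E-\curl\tilde B+\delta^{-1}J(\tilde F)=S_E,\qquad \p_t\tilde B+\curl\tilde E=0 .
\end{aligned}\right.
\end{equation}
If $\hat w=w$, $\Sigma=0$, and $S=(S_F,S_E,0)$ is minus the residual of $W^a$, then \eqref{lin} says that $W^a+w$ solves the evolution equations in \eqref{VML}.

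\begin{prop}[A priori estimate]\label{Pap}
Let $k\ge5$, let $\delta$ be small, and assume \eqref{ball} and $\Sigma=0$. Then \eqref{lin} has a unique solution with given data, and
\[
\tn w_{3,k}\lesssim\delta^{-11}\Big(\|w(0)\|_{3,k+12}+\sup_{[0,T]}\|S\|_{3,k+12}\Big),
\]
with a constant independent of $\hat w$.
\end{prop}

\section{Lower order energy estimates}

\begin{lem}\label{Llow}
Let $k\ge5$, let $\delta$ be small, and assume \eqref{ball}. Then \eqref{lin} is uniquely solvable, and for $t\le T$
\[
\|w(t)\|_{0,k}^2+\int_0^t\|\nabla_v\tilde F\|_{0,k-2}^2\lesssim\delta^{-4}\Big(\|w(0)\|_{0,k}^2+\int_0^t\big(\|S\|_{0,k}^2+\|\Sigma\|_{0,k+2}^2\big)\Big).
\]
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the diffusion matrix of $\epsilon^{-1}Q_s(F,\cdot)$. By \eqref{Wa} and \eqref{ball},
\begin{equation}\label{close}
\sup_{t,x}\big(|F-M|_5+|E|+|B-B_0|\big)\lesssim\delta .
\end{equation}
Hence $\mathfrak a\gtrsim\jv^{-3}$ by Lemma \ref{LA}. For any positive weight $\mu(x,v)$ and $\tilde F=\mu p$, integration by parts gives
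\begin{equation}\label{GRE}
\iint p\,\cT\tilde F=\frac12\frac d{dt}\iint\mu p^2+\iint\mu\,\mathfrak a\nabla_vp\cdot\nabla_vp+\frac12\iint p^2\,\cT\mu .
\end{equation}
Integrals in $v$ include the sum over species. Take $\mu$ as in \eqref{mu}, write $\tau=\delta^2\jv^{-2k}$, and set
\[
\cE=\iint\mu p^2+\int\frac{|\tilde E|^2+|\tilde B|^2}\theta,\qquad D=\iint\mu\jv^{-3}|\nabla_vp|^2 .
\]

\textbf{Step 1.} The weight. For each $n$ we have $\jv^nM\le\tau$ when $|v|^2\ge C_{n,k}|\ln\delta|$. Therefore
\begin{equation}\label{log}
\jv^nM\lesssim|\ln\delta|^{n/2}(M+\tau).
\end{equation}
It follows that $\mu$ is comparable to $M+\tau$, and that $|\nabla_v\mu|\lesssim\min(\jv,|\ln\delta|^{1/2})\,\mu$. In particular,
\begin{equation}\label{equiv}
\|w\|_{0,k}^2\lesssim\cE\lesssim\delta^{-2}\|w\|_{0,k}^2,\qquad \|\nabla_v\tilde F\|_{0,k-2}^2\lesssim D+\cE .
\end{equation}

\textbf{Step 2.} Estimate on $\cT\mu$. The magnetic force annihilates $M$ and $\t{}\!\tau$, and $Q(M,M)=0$. Since $\ell\cdot\nabla_xM=0$,
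\[
v\cdot\nabla_xM-Z(v\times B_0)\cdot\nabla_v(\rho\cdot\nabla_xM)=0 .
\]
By \eqref{close}, the remaining transport and force terms, together with $Q(M,\mu-M)$, are $O(\jv M+\delta\jv^6M+\tau)$. We write $Q(F-M,\mu)$ in non-divergence form and apply \eqref{A2}. With \eqref{log} this yields
\[
|\cT\mu|\lesssim|\ln\delta|^{1/2}(1+H)\,\mu,\qquad\text{for some $H\ge0$ with}\quad\sup_{t,x}|H|_5\lesssim\delta .
\]
The embedding $H^1_v\subset L^4_v$ gives $\iint H\mu p^2\lesssim\delta\|\jv^{-5/2}\sqrt\mu\,p\|_{L^2_xH^1_v}^2\lesssim\delta(D+\cE)$. Thus
\[
\iint p^2|\cT\mu|\lesssim|\ln\delta|^{1/2}(\cE+\delta D).
\]

\textbf{Step 3.} The electromagnetic coupling. Test the field equations with $(\tilde E,\tilde B)/\theta$. The curl terms contribute $O(\cE)$. The current and the force acting on $M$ together contribute
\[
\frac1\delta\iint\frac q\theta\,\tilde E\cdot v\,(\mu-M)\,p=\iint\frac q\theta\,\tilde E\cdot v\,\Big(\frac\tau\delta-\rho\cdot\nabla_xM\Big)p=O(\cE),
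\]
because $\int|v|^2\tau\,dv\lesssim\delta^2$. The force acting on $F^a-M$ and the term $Q(\tilde F,F^a)$ also contribute $O(\cE)$, by \eqref{Wa} and \eqref{A4}. The sources are estimated using $\mu\gtrsim\tau$. We arrive at
\[
\frac{d\cE}{dt}+cD\lesssim|\ln\delta|^{1/2}\cE+\delta^{-2}\big(\|S\|_{0,k}^2+\|\Sigma\|_{0,k+2}^2\big).
\]
Since $\exp(CT|\ln\delta|^{1/2})\le\delta^{-2}$, Gronwall's inequality and \eqref{equiv} give the estimate.

\textbf{Step 4.} Solvability. By density we may take data and sources with all polynomial moments. For fixed $\delta$ and any $k'$, identity \eqref{GRE} with the weight $\jv^{-2k'}$ gives an energy inequality for $\cT$; the term with $H$ is absorbed by interpolating $L^4_v$ between $L^2_v$ and $H^1_v$. So $\cT\tilde F=S_F+\nabla_v\cdot\Sigma$ is solvable by the variational method for linear kinetic Fokker-Planck equations \cite[Appendix A]{Deg}. The solution has all moments, which justifies \eqref{GRE}. The terms of \eqref{lin} containing $F^a$ or $J$ are bounded operators for each $\|\cdot\|_{0,k'}$ with $k'\ge5$, and they are added by iteration.
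\end{proof}

\section{High order energy estimates}

\begin{proof}[Proof of Proposition \ref{Pap}]
Let $1\le|\alpha|=l\le3$. Then $\p_x^\alpha w$ solves \eqref{lin} with source $\p_x^\alpha S$ and with commutators of the form $\nabla_v\cdot\Sigma^\alpha$. The field $\Sigma^\alpha$ is a linear combination, over $0<\beta\le\alpha$, of
\[
\delta^{-1}\p_x^\beta(E+v\times B)\,\p_x^{\alpha-\beta}\tilde F,\qquad \delta^{-1}\p_x^{\alpha-\beta}(\tilde E+v\times\tilde B)\,\p_x^\beta F^a,
\]
and of the fluxes of $Q(\p_x^\beta F,\p_x^{\alpha-\beta}\tilde F)$ and $Q(\p_x^{\alpha-\beta}\tilde F,\p_x^\beta F^a)$. The fluxes are bounded by \eqref{A3}. For factors coming from $W^a$ we use \eqref{Wa}. For factors coming from $\hat w$ we use \eqref{ball} and
\[
\|\p^\beta\varphi\,\p^{\alpha-\beta}\psi\|_{L^2(\T^3)}\lesssim\|\varphi\|_{H^3}\|\psi\|_{H^{l-1}} .
\]
This inequality follows from the pairings $L^\infty L^2$, $L^4L^4$ and $L^2L^\infty$ for $|\beta|=1,2,3$, and it holds for Hilbert-valued functions. Hence
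\[
\Big(\int_0^T\|\Sigma^\alpha\|_{0,k+2}^2\Big)^{1/2}\lesssim\sum_{i=1}^l\delta^{-i}\tn w_{l-i,k+4}.
\]
Only derivatives of order less than $l$ occur on the right. Lemma \ref{Llow} and induction on $l$ give
\[
\tn w_{l,k}\lesssim\delta^{-2-3l}\big(\|w(0)\|_{l,k+4l}+\sup_t\|S\|_{l,k+4l}\big).
\]
The same argument with a difference quotient in place of the last derivative shows that these derivatives exist.
\end{proof}

\section{Weighted energy estimates for the limit equations}

\subsection{A general existence result}
Let $\mathfrak M$ be either $\T^3$ or, for fixed $r$, the manifold $\mathfrak N$ with the measure induced by $dx\,dy$. The symbol $\p$ stands for the fields $\p_{x_i}$ on $\T^3$. On $\mathfrak N$ it stands for $\p_{z_1},\p_{z_2}$ and the components of $\np$. We write $\nabla=(\np,\nabla_v)$, where $\np$ is absent on $\T^3$.

By rotating $\ell(x)$ to the third axis, we identify gyrotropic functions with axisymmetric functions of $v\in\R^3$. The unknown is $U=(g,u)$, with $g=(g_s)$ axisymmetric. On $\T^3$ the component $u(t,x)$ lies in $\R^6$. On $\mathfrak N$ it is absent, and $g$ has zero average in $y$. Velocity weights act on $g$ only. Put $H^l=H^l(\mathfrak M;L^2_v)$ and $\|\cdot\|=\|\cdot\|_{H^0}$. Let $\cS_0$ be the class of smooth $U$ for which all derivatives of $g$ decay faster than every exponential in $v$.

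We consider operators on this space, smooth in $t$, with the following properties.

\begin{itemize}
\item[(H1)] $\cD U=\big(v_3\,\ell\cdot\nabla_xg+X\cdot\nabla g-\nabla\cdot(\mathfrak a\nabla g)+c_0g,\ 0\big)$. The first two terms form a divergence-free vector field that annihilates $|v|$. We have $\jv^{-3}\lesssim\mathfrak a\lesssim1$ and $|c_0|\lesssim1$. The coefficients and all their derivatives grow at most polynomially in $v$.
\item[(H2)] For all $l,j,\lambda,\alpha$,
\[
\|e^{\lambda\jv}\nabla_v^j\cK U\|_{H^l}\lesssim\sum_{i\le j}\|\nabla_v^iU\|_{H^{l+j+1}},\qquad \|[\p^\alpha,\cK]U\|\lesssim\|U\|_{H^{|\alpha|}}.
\]
\item[(H3)] There is a symmetric time-independent operator $P$ such that $\jv^nP$, $\jv^n\nabla P$ and $[\p,P]$ are bounded for all $n$. The scalar product $(U,U')_*=(U,U'+PU')$ is equivalent to the usual one, and
\[
((\cD+\cK)U,U)_*\ge c\|\jv^{-3/2}\nabla g\|^2-C\|U\|^2 .
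\]
\item[(H4)] $\cB(U,U')=V[U]\cdot\np g'$, where $V$ is linear, $\np\cdot V=0$, and for all $l,j,v$,
\[
\|\nabla_v^jV[U](\cdot,v)\|_{H^l(\mathfrak M)}\lesssim\jv^{l+1}\|U\|_{H^{l+j}} .
\]
On $\T^3$ we set $\cB=0$.
\end{itemize}

\begin{prop}\label{Pgen}
Assume {\rm(H1)--(H4)}, and let the initial data belong to $\cS_0$.
\begin{enumerate}
\item[(a)] For $U_0,U_1,S\in\cS_0$ on $[0,T]$, the equation $\p_tU+(\cD+\cK)U+\cB(U_0,U)+\cB(U,U_1)=S$ has a unique solution in $\cS_0$ on $[0,T]$.
\item[(b)] The equation $\p_tU+(\cD+\cK)U+\cB(U,U)=0$ has a unique solution in $\cS_0$ on a short time interval.
\end{enumerate}
If the data and the operators depend smoothly on $r$ in a compact set, so does the solution.
\end{prop}

\begin{proof}
Add the term $\nu\sum\p^*\p U$, with $0<\nu\le1$, to the left side. For fixed $\nu$ the operator $\cK$ is of lower order. To solve the viscous problem, cut off the first-order coefficients radially in $v$ and add a small multiple of $-\Delta_v$, which makes it uniformly parabolic. These modifications are removed by estimating $\|e^{\lambda\jv}\p^\alpha g\|$ with $\lambda$ decreasing in $|\alpha|$, so that each commutator is controlled by the dissipation of lower order. This gives a local solution $U^\nu$, which is global in case (a). We need bounds as $\nu\to0$. In case (b) we work, for now, on an interval $[0,T]\subset[0,1]$ where
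\begin{equation}\label{flat}
|U|_\flat:=\|U\|_{H^5}+\|e^{\jv}g\|\le|U(0)|_\flat+2 .
\end{equation}
For $l\ge5$ and $\lambda\ge1$ define
\[
E_l=\sum_{|\alpha|\le l}\|\p^\alpha U\|_*^2,\quad D_l=\sum_{|\alpha|\le l}\|\jv^{-\frac32}\nabla\p^\alpha g\|^2,\quad
E^w=\|e^{\lambda\jv}g\|^2,\quad D^w=\|\jv^{-\frac32}e^{\lambda\jv}\nabla g\|^2 .
\]

\textbf{Step 1.} The weighted estimate. The transport terms, including $V\cdot\np$, are skew and commute with $e^{\lambda\jv}$. The term $\cK U$, and in case (a) the term $\cB(U,U_1)$, are treated as sources. This gives
\begin{equation}\label{Ew}
\frac{d}{dt}E^w+cD^w\le C_\lambda(E^w+E_1+1).
\end{equation}

\textbf{Step 2.} The highest order estimate. Interpolation on $\mathfrak M$ at fixed $v$ gives, for all $n$ and all $\gamma>0$,
\begin{equation}\label{interp}
\|\jv^n\nabla g\|_{H^{l-1}}^2\le\gamma D_l+C_{n,\gamma}D^w,\qquad \|\jv^ng\|_{H^{l-1}}^2\le C_n(E_l+E^w),
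\end{equation}
and also $\|\jv^ng\|_{H^4}\le C_n|U|_\flat$. Apply $\p^\alpha$ with $|\alpha|\le l$, take the $*$-product with $\p^\alpha U$, and use (H3). The remaining terms are estimated as follows.
\begin{itemize}
\item The commutator with $\cK$ contributes $O(E_l)$ by (H2).
\item The commutators with $X\cdot\nabla$, $\nabla\cdot\mathfrak a\nabla$ and $c_0$ contribute at most $C\|\jv^n(g,\nabla g)\|_{H^{l-1}}(D_l+E_l)^{1/2}$, for some $n$.
\item The commutator with $v_3\ell\cdot\nabla_x$ contributes $O(\|\jv^{1/2}g\|_{H^l}^2+E_l)$.
\item By skewness, $(V\cdot\np\p^\alpha g,\p^\alpha U)_*=-(V\p^\alpha g,\np P\p^\alpha U)=O(E_l)$.
\item In case (b), Moser's commutator inequality at fixed $v$ and (H4) give
\[
\|[\p^\alpha,V[U]\cdot\np]g\|\lesssim\|U\|_{H^4}\|\jv^5\nabla g\|_{H^{l-1}}+\|U\|_{H^l}\|\jv^{l+1}g\|_{H^4}.
\]
In case (a), $V[U_0]$ is treated like $X$, and $\|\cB(U,U_1)\|_{H^l}\lesssim\|U\|_{H^l}$.
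\end{itemize}
With \eqref{flat} and \eqref{interp} we obtain
\begin{equation}\label{El}
\frac d{dt}E_l+cD_l+c\nu E_{l+1}\le C_l\big(\|\jv^{1/2}g\|_{H^l}^2+E_l+E^w+D^w+1\big),
\end{equation}
where $C_l$ depends on neither $\lambda$ nor $\nu$.

Put $R=(l/\lambda)|\ln\nu|$. For $\jv>R$, interpolation on $\mathfrak M$ gives
\[
\jv\|g\|_{H^l(\mathfrak M)}^2\le\gamma\nu\|g\|_{H^{l+1}(\mathfrak M)}^2+C_\gamma\nu^{-l}\jv^{l+1}\|g\|_{L^2(\mathfrak M)}^2,
\]
and in this region $\nu^{-l}\jv^{l+1}\lesssim e^{2\lambda\jv}$. Hence $\|\jv^{1/2}g\|_{H^l}^2\lesssim RE_l+\gamma\nu E_{l+1}+C_\gamma E^w$. Choose $\gamma$ small and add a large multiple of \eqref{Ew} to \eqref{El}. Gronwall's inequality gives $E_l+E^w\le C_{l,\lambda}\,\nu^{-C_l'T/\lambda}$, with $C_l'$ independent of $\lambda$. We are free to increase $\lambda$. Therefore, for \emph{all} $l$ and $\lambda$,
\begin{equation}\label{sub}
\|U^\nu\|_{H^l}+\|e^{\lambda\jv}g^\nu\|\le C_{l,\lambda}\,\nu^{-1/4}.
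\end{equation}
In particular, in case (b) the viscous solution persists as long as \eqref{flat} holds.

\textbf{Step 3.} Convergence. The difference $U^\nu-U^{\nu/2}$ solves a linear viscous equation with zero data and source $-\frac\nu2\sum\p^*\p U^\nu$. Its $H^0$ estimate involves no commutator. By (H3), (H4) and \eqref{flat}, the Gronwall constant is thus independent of $\nu$, and $\|U^\nu-U^{\nu/2}\|\lesssim t\nu^{3/4}$. Interpolation with \eqref{sub}, for the indices $2l$ and $2\lambda$, gives
\begin{equation}\label{Cauchy}
\|U^\nu-U^{\nu/2}\|_{H^l}+\|e^{\lambda\jv}(g^\nu-g^{\nu/2})\|\le C_{l,\lambda}\,t^{1/2}\nu^{1/4}.
\end{equation}
This is summable over $\nu=2^{-j}$, $j\ge0$. In case (b), choose $T$ so small that $|U^1|_\flat\le|U(0)|_\flat+1$ and that the sum of the right sides of \eqref{Cauchy}, for $l=5$ and $\lambda=1$, is less than $1$. Induction on $j$ and continuity in $t$ then give \eqref{flat} on $[0,T]$ for every $\nu=2^{-j}$. In both cases the sequence converges to a solution with $e^{\lambda\jv}U\in C([0,T];H^l)$ for all $l,\lambda$. The $H^0$ estimate gives uniqueness.

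\textbf{Step 4.} Remaining derivatives. All weights and all derivatives on $\mathfrak M$ are now controlled, and the equation is parabolic in $v$ with polynomial degeneracy. Suppose that $e^{\lambda\jv}\nabla_v^ig\in L^2_tH^l$ for $i\le j$ and all $l,\lambda$. By (H1), (H2) and (H4), this controls every commutator and source in the energy estimate for $\nabla_v^jg$. That estimate gives the same bound for $\nabla_v^{j+1}g$, and a bound for $\nabla_v^jg$ uniform in $t$. Time derivatives are read from the equation. So $U\in\cS_0$, with bounds that are uniform on bounded sets of data.

Finally, difference quotients in $r$ satisfy equations of type (a) with bounded data. Iterating this observation gives smoothness in $r$.
\end{proof}

\subsection{The gyrokinetic system}
\begin{lem}\label{LGK}
In the unknown $g=\sqrt{\theta/M}\,(h-q\chi M/\theta)$, the system \eqref{GK} has the form of Proposition \ref{Pgen}(b) on $\mathfrak N$.
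\end{lem}

\begin{proof}
Let $\hat h=\sqrt{\theta/M}\,h$. We work over a fundamental domain of \eqref{twist}, on a Fourier mode $e^{i\eta\cdot y}$ with $\eta\in\mathbb Z^2\setminus\{0\}$. There $\np=i\mathbf k$, where $\mathbf k=\eta\cdot\nabla Y$ and $|\mathbf k|$ is comparable to $|\eta|$. Define
\[
\mathsf J\hat h=(\sigma,J)(h^\sharp)\in\mathbb C^4,\qquad \mathsf D={\rm diag}\big((|\mathbf k|^2+\Lambda)^{-1},-|\mathbf k|^{-2}\mathbb I_3\big).
\]
The gyroaverage is the adjoint of $h\mapsto h^\sharp$, so $g=(I-\mathsf J^*\mathsf D\mathsf J)\hat h$. By Cauchy-Schwarz, $|\sigma(h^\sharp)|^2\le\Lambda\|\hat h\|_{L^2_v}^2$. Hence
\[
C\ge I-\mathsf J^*\mathsf D\mathsf J\ge\frac{|\mathbf k|^2}{|\mathbf k|^2+\Lambda}\ge c>0 .
\]
Call the inverse $I+P$. The kernel of $\mathsf J$ is the angular average of $q(1,v)\sqrt{M/\theta}\,e^{-i\mathbf k\cdot\rho}$, so each derivative in $x$ or $v$ costs at most a factor $|\eta|$. By Leibniz's rule the same holds for the $x$-derivatives of $I+P$, in operator norm. The identity $P=\mathsf J^*\mathsf D\mathsf J+\mathsf J^*\mathsf D\mathsf J(I+P)\mathsf J^*\mathsf D\mathsf J$ then shows that the kernel of $P$ satisfies
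\begin{equation}\label{kerP}
|\p_x^\alpha\p_v^\beta P(x,\eta,v,v')|\lesssim|\eta|^{|\alpha|+|\beta|-2}e^{-c(|v|^2+|v'|^2)} .
\end{equation}
This gives the bounds on $P$ in (H3). In the same way, $V[g]=V_\chi$ satisfies (H4). Since $V_\chi\cdot\np\chi=0$, the nonlinear term is $V_\chi\cdot\np g$.

The operator $\sS$ commutes with $\sqrt{\theta/M}$. In the rotated variables,
\[
\sS=v_3\,\ell\cdot\nabla_x+\tfrac12(\dv\ell)\big(|v_\perp|^2\p_{v_3}-v_3v_\perp\cdot\nabla_{v_\perp}\big),
\]
which is divergence free and annihilates $|v|$. The same is true of $V_D\cdot\np$. For the collisions we use \eqref{A5}. We have $\nabla_v\hat h^\sharp=(\nabla_v\hat h-\Omega^{-1}\np\hat h\times\ell)^\sharp$, and the cross terms in the Dirichlet form vanish after averaging in angle. Therefore
\[
\av{\nabla_v\cdot(\mathfrak a_0\nabla_v\hat h^\sharp)}=\nabla_v\cdot(\mathfrak a_0\nabla_v\hat h)+\frac{{\rm tr}\,\mathfrak a_0-\mathfrak a_0\ell\cdot\ell}{2\Omega^2}\,\Delta_\perp\hat h .
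\]
So $\sS$, $V_D\cdot\np$ and the average of $-\epsilon^{-1}Q(M,\cdot)$ form an operator $\cD$ satisfying (H1). The equation becomes
\[
\p_tg+(\cD+\cK_0)(I+P)g+V_\chi\cdot\np g=0,
\]
where $\cK_0$ collects $V_\chi\cdot\nabla_xM$ and $-\epsilon^{-1}\av{Q(h^\sharp,M)}$. By \eqref{A4}, $e^{\lambda\jv}\cK_0$ is bounded on every $H^l$. A $v$-derivative of $\cK_0\hat h$ either passes to $\hat h$ or costs at most $|\eta|$.

Put $\cK=\cD P+\cK_0(I+P)$. By \eqref{kerP}, $\cD P=P_1\,\ell\cdot\nabla_x+|\eta|^2P_2$, where $P_1$ and $P_2$ again satisfy \eqref{kerP}. This gives (H2). Finally,
\[
((\cD+\cK)g,g)_*=((\cD+\cK_0)\hat h,\hat h)\ge c\|\jv^{-3/2}\nabla\hat h\|^2-C\|\hat h\|^2 ,
\]
and $\nabla P$ is bounded. This is (H3).
\end{proof}

Theorem \ref{T1} follows from Lemma \ref{LGK} and Proposition \ref{Pgen}(b). The support in $r$ is preserved, because $r$ is only a parameter.

\subsection{The mean system}
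On mean profiles $w=(f,e,b)$ we use, at each $x$, the norm given by $\sum_s\int\theta f_s^2/M_s\,dv+|e|^2+|b|^2$. Define
\[
\cL_0w=\Big(Z(v\times B_0)\cdot\nabla_vf-\frac q\theta e\cdot vM,\ J(f),\ 0\Big),\qquad
\cL_1w=\Big(v\cdot\nabla_xf-\frac1\epsilon Lf,\ -\curl b,\ \curl e\Big).
\]
The operator $\cL_0$ is skew. It preserves the finite-dimensional space where $f_s=m_su_s\cdot vM_s/\theta$. On that space its kernel is given by $e=B_0\times u_s$ for all $s$ and $\sum q_sn_su_s=0$, so its rank does not depend on $x$. On the orthogonal complement it generates the rotations about $\ell$. Its null space is therefore
\begin{equation}\label{N}
\cN=\Big\{\Big(\bar h+\frac{m}\theta u\cdot vM,\ B_0\times u,\ b\Big):\ \bar h\text{ gyrotropic},\ J(\bar h)=0,\ u\cdot\ell=0\Big\}.
\end{equation}
Let $\Pi(x)$ be the orthogonal projection onto $\cN$. The equation $\cL_0w=R$ is solvable exactly when $\Pi R=0$: one inverts a matrix and integrates in the gyroangle. Both $\Pi$ and this solution operator preserve $\cS$ and $\cG$. Also, $\Pi(R,0,0)=0$ if and only if
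\begin{equation}\label{orth}
\av{R_s}=c\,q_sv_\parallel M_s\ \text{ with $c$ independent of $s$ and $v$},\qquad \sum_sm_s\int v_\perp R_s\,dv=0 .
\end{equation}

\begin{lem}\label{Lmean}
Let $\mathcal C(t,x)$ be a smooth finite-rank operator with kernel in $\cS$. For a source and initial data in $\cS$ with values in $\cN$, the equation $\p_tU+\Pi(\cL_1+\mathcal C)U=S$ has a unique solution in $\cS$ on $[0,T]$ with values in $\cN$.
\end{lem}

\begin{proof}
The coordinates $\sqrt{\theta/M}\,\bar h$, $(\sum m_sn_s+|B_0|^2)^{1/2}u$ and $b$ embed $\cN$ isometrically in the space of Section 5.1. The projection $\Pi'$ onto the image differs from the identity by a smooth finite-rank operator with Gaussian kernel. Extend $\Pi(\cL_1+\mathcal C)$ to the whole space by composing it on the right with $\Pi'$. The extended equation preserves $(I-\Pi')U=0$.

Let $\cD$ be formed from $\sS$ and $-\epsilon^{-1}Q(M,\cdot)$, as in Lemma \ref{LGK}. The rest, $\cK$, consists of $-\epsilon^{-1}Q(\cdot,M)$ and of differential operators in $x$ of order at most one. The coefficients of the latter have finite rank and kernels in $\cS_0$. So (H1) and (H2) hold.

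For $U=(f,e,b)$ with values in $\cN$, the curl terms cancel and
\[
(\cL_1U,U)=-\frac12\iint f^2\,v\cdot\nabla_x\frac\theta M-\frac1\epsilon\iint\frac\theta M\,\bar h\,L\bar h .
\]
The part of the first integral that is quadratic in $\bar h$ vanishes, because $\bar h$ is gyrotropic and $\ell\cdot\nabla_x(\theta/M)=0$. The other parts are $O(\|U\|^2)$. By \eqref{A4} and \eqref{A5}, (H3) holds with $P=0$. Now apply Proposition \ref{Pgen}(a).
\end{proof}

\section{Construction of the expansion}

\subsection{Gyroaverages}
The flow of $\sG$ is periodic, and its invariants are $y-\rho\cdot\nabla Y$, $|v|$ and $v_\parallel$. The average of $g$ over its orbits is $\av g^\sharp$. Hence $\ker\sG$ consists of the functions $h^\sharp$ with $h$ gyrotropic. The equation $\sG g=R$ is solvable exactly when $\av R=0$, by integration along the orbit, and this preserves $\cS$ and $\cG$. We also have $\av{g_1\sG g_2}=-\av{g_2\sG g_1}$.

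\begin{lem}\label{Lav}
Let $h$ be a gyrotropic profile, let $\phi,A$ be oscillating, and let $\bar u\perp\ell$ and $\bar b$ be mean profiles. Put
\[
\bar e=B_0\times\bar u,\qquad K=\bar e-\np\phi+v\times(\bar b+\np\times A),\qquad f^\flat=\frac{m\bar u\cdot v-q\phi}\theta M-\rho\cdot\nabla_xM .
\]
Then
\begin{align}
\av{v\cdot\nabla_xh^\sharp}&=\sS h+V_D\cdot\np h,\label{av1}\\
\av{ZK\cdot\nabla_vh^\sharp}&=\big(V_\chi+\bar u+v_\parallel\bar b/|B_0|\big)\cdot\np h,\label{av2}\\
\av{ZK\cdot\nabla_vf^\flat-q\phi\,v\cdot\nabla_x(M/\theta)}'&=V_\chi\cdot\nabla_xM-\frac{qM}\theta\,\bar u\cdot\np\chi .\label{av3}
\end{align}
\end{lem}

\begin{proof}
For \eqref{av1} and \eqref{av2} it is enough, by the chain rule, to average the derivatives of the invariants of $\sG$.

The average of $v$ is $v_\parallel\ell$, and $\av{v\otimes v}=\frac12|v_\perp|^2\mathbb I+(v_\parallel^2-\frac12|v_\perp|^2)\ell\otimes\ell$. Thus $\av{v\cdot\nabla_xv_\parallel}=\frac12|v_\perp|^2\dv\ell$. Next, $\rho\cdot\nabla Y_i=v\cdot\zeta$ with $\zeta=\nabla Y_i\times\ell/\Omega$. Put $\kappa=\ell\cdot\nabla\ell$. Using $\zeta\cdot\ell=0$, $\ell\cdot\nabla Y_i=0$ and $(\curl\ell)_\perp=\ell\times\kappa$, we find
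\[
\ell\otimes\ell:\nabla\zeta=-\frac{\nabla Y_i\cdot(\ell\times\kappa)}\Omega,\qquad
\dv\zeta=-\nabla Y_i\cdot\curl\frac\ell\Omega=-\frac{\nabla Y_i\cdot\big(\ell\times(\kappa+\nabla\ln|B_0|)\big)}\Omega .
\]
Hence $-\av{v\otimes v}:\nabla\zeta=V_D\cdot\nabla Y_i$. This proves \eqref{av1}.

The oscillating part of $K$ is $K'=-\np(\phi-v\cdot A)-\sG A$. Therefore
\[
K'\cdot v=-\sG\phi,\qquad \av{K'}=-\np\chi,\qquad \av K=-\np\chi+\bar e+v_\parallel\ell\times\bar b .
\]
In particular $\av{K\cdot v}=\av{K\cdot\ell}=0$. Moreover $-ZK\cdot\nabla_v\rho=K\times\ell/|B_0|$. This proves \eqref{av2}.

For \eqref{av3}, omit the terms independent of $y$. The three parts of $f^\flat$ then give
\begin{align*}
\av{ZK'\cdot\nabla_v(m\bar u\cdot vM/\theta)}&=-\frac{qM}\theta\bar u\cdot\np\chi+\frac{qmM}{\theta^2}\av{(\bar u\cdot v)\sG\phi}
=-\frac{qM}\theta\bar u\cdot\np\chi-\frac{q^2M}{\theta^2}\av{\phi\,\bar e\cdot v},\\
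\av{ZK\cdot\nabla_v(-q\phi M/\theta)}&=\frac{q^2M}{\theta^2}\av{\phi(\bar e\cdot v-\sG\phi)}=\frac{q^2M}{\theta^2}\av{\phi\,\bar e\cdot v},\\
\av{ZK'\cdot\nabla_v(-\rho\cdot\nabla_xM)}&=V_\chi\cdot\nabla_xM-q\av{\rho\,\sG\phi}\cdot\nabla_x\frac M\theta
=V_\chi\cdot\nabla_xM+q\av{\phi v_\perp}\cdot\nabla_x\frac M\theta .
\end{align*}
Adding them and using $\ell\cdot\nabla_x(M/\theta)=0$ gives \eqref{av3}.
\end{proof}

The next lemma makes the hierarchy triangular.

\begin{lem}\label{Lnull}
{\rm(a)} Let $h$ be gyrotropic and oscillating, with $\phi,A$ given by the second line of \eqref{GK}. Put $f'=h^\sharp-q\phi M/\theta$, and let $K'$ be as in Lemma \ref{Lav}. Then $\Pi\big(\overline{ZK'\cdot\nabla_vf'},0,0\big)=0$.

{\rm(b)} Let $U=(f,e,b)$ and $U_1=(f_1,e_1,b_1)$ lie in $\cN$. Then $\Pi\big(Z(e_1+v\times b_1)\cdot\nabla_vf,0,0\big)$ depends on $U$ through a finite-rank operator with kernel in $\cG$. It vanishes if $U_1=U$ and $\sigma(f)=0$.
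\end{lem}

\begin{proof}
(a) We check \eqref{orth}. The proof of Lemma \ref{Lav} gives $\av{ZK'\cdot\nabla_vf'}=V_\chi\cdot\np h$, which has zero mean in $y$. Since $\np\cdot J(h^\sharp)=\sigma(\sG h^\sharp)=0$, we have $\np\cdot A=0$. So the fields $e'=-\np\phi$ and $b'=\np\times A$ satisfy $\np\cdot e'=\sigma(f')$ and $\np\times b'=J(f')$. The total momentum of $ZK'\cdot\nabla_vf'$ is therefore $-e'\np\cdot e'-(\np\times b')\times b'$. This is a divergence in $y$, because $\np\times e'=0$ and $\np\cdot b'=0$.

(b) Write $f$ as in \eqref{N}. By \eqref{av2}, the term with $\bar h$ has zero gyroaverage. The total momentum of the whole expression is $-\sigma(f)e_1$. This proves the first claim. If $U_1=U$, then $e\cdot u=0$, and the gyroaverage equals $qv_\parallel M\,(\ell\times b)\cdot u/\theta$. So \eqref{orth} holds when $\sigma(f)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{Pexp}}
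Put $f'=g-q\phi M/\theta$. By the formula for $e'$ in \eqref{oscM}, the oscillating part of \eqref{two} is
\begin{equation}\label{osc}
\frac1\delta\sG g+(\p_t+v\cdot\nabla_x)g-\frac{qM}\theta\p_t(\phi-v\cdot A)-q\phi\,v\cdot\nabla_x\frac M\theta+(ZK\cdot\nabla_vf)'=\frac1\epsilon\big(Lg+\delta Q(f,f)'\big).
\end{equation}
The wave equations become
\begin{equation}\label{pot}
(\Box+\Lambda)\phi=\sigma(g),\qquad \Box A=J(g).
\end{equation}
For $\bar w=(\bar f,\bar e,\bar b)$, the mean evolution equations are
\begin{equation}\label{mean}
\frac1\delta\big(\cL_0\bar w+(v\cdot\nabla_xM,-j_0,0)\big)+(\p_t+\cL_1)\bar w+\Big(\overline{ZK\cdot\nabla_vf}-\frac\delta\epsilon\overline{Q(f,f)},0,0\Big)=0 .
\end{equation}
A subscript $j$ on an unknown denotes the coefficient of $\delta^j$. The operator $\Box=-\Delta_\perp+O(\delta)$ is invertible on formal series of oscillating profiles. So \eqref{pot} determines $(\phi_j,A_j)$ from $g_j$ by the operators in \eqref{GK}, up to terms of lower index.

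\textbf{Step 1.} The leading mean profile. Let
\begin{equation}\label{fstar}
f^*=-\rho\cdot\nabla_xM+c(x)\,qv_\parallel M,\qquad w^*=(f^*,0,0).
\end{equation}
The first term carries the current $\ell\times\nabla(\sum n_s\theta)/|B_0|$, which equals $(j_0)_\perp$ by \eqref{equil}. Choose $c$ so that $J(f^*)=j_0$. Then the equations of order $\delta^{-1}$ hold if $\bar w_0=w^*+U_0$ and $g_0=h_0^\sharp$, with $U_0=(\bar f_0-f^*,B_0\times\bar u,\bar b_0)\in\cN$ and $h_0$ gyrotropic.

Using Lemma \ref{Lmean}, define $U_0$ by the linear problem
\begin{equation}\label{mean0}
\p_tU_0+\Pi\cL_1U_0+\Pi\big(Z(B_0\times\bar u+v\times\bar b_0)\cdot\nabla_vf^*,0,0\big)=-\Pi\cL_1w^*,\qquad U_0(0)=0 .
\end{equation}
Pairing with $(qM/\theta,0,0)\in\cN$ gives $\p_t\sigma(\bar f_0)=-\dv j_0=0$. So $\sigma(\bar f_0)=0$. By Lemma \ref{Lnull}, \eqref{mean0} is then exactly the solvability condition for \eqref{mean} at order $\delta^0$, whatever $h_0$ is.

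\textbf{Step 2.} The leading oscillating profile. By Lemma \ref{Lav}, the solvability condition for \eqref{osc} at order $\delta^0$ is
\begin{equation}\label{GKshift}
(\p_t+\bar u\cdot\np)\Big(h_0-\frac{q\chi_0}\theta M\Big)+\sS h_0+\Big(\frac{v_\parallel\bar b_0}{|B_0|}+V_D+V_{\chi_0}\Big)\cdot\np h_0+V_{\chi_0}\cdot\nabla_xM=\frac1\epsilon\av{Lh_0^\sharp}.
\end{equation}
The last component of \eqref{mean0} gives $\bar b_0=\curl(\xi\times B_0)$. Hence
\[
\bar b_0\cdot\nabla Y_i=\dv\big((\xi\times B_0)\times\nabla Y_i\big)=B_0\cdot\nabla(\xi\cdot\nabla Y_i),\qquad \bar u\cdot\nabla Y_i=\p_t(\xi\cdot\nabla Y_i).
\]
So the substitution $h_0(t,x,y,v)=h(t,x,y-\xi\cdot\nabla Y,v)$ transforms \eqref{GKshift} into \eqref{GK}. We define $h_0$ in this way from the given solution $h$.

\textbf{Step 3.} Higher orders. Let $j\ge1$. Suppose that the coefficients of index less than $j$ are known, and that the solvability conditions at order $\delta^{j-1}$ hold. The equations of that order then determine $\bar w_j$ and $g_j$ up to elements $U_j\in\cN$ and $h_j^\sharp$.

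The equations are quadratic. Hence the solvability conditions at order $\delta^j$ are the linearization of those at order $\delta^0$, applied to $(U_j,h_j)$, with a known source in $\cS$. By polarization of Lemma \ref{Lnull}(a), the mean condition does not contain $h_j$. By Lemma \ref{Lnull}(b), it has the form treated in Lemma \ref{Lmean}. We solve it on $[0,T]$, choosing $U_j(0)$ so that
\begin{equation}\label{init}
\bar b_j(0)=0,\qquad \sigma(\bar f_j(0))=\dv\bar e_{j-1}(0).
\end{equation}
This is possible with $U_j(0)$ of the form $(c\,qM,0,b)$.

Once $U_j$ is known, the oscillating condition is the linearization of \eqref{GKshift} in $h_0$, with a known source. After the shift of Step 2, Lemma \ref{LGK} and Proposition \ref{Pgen}(a) solve it on all of $[0,T]$, with $h_j(0)=0$. Every term of its source has an oscillating factor, so the support in $r$ does not grow. This completes the induction.

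At $t=0$, all coefficients and their time derivatives are obtained from $h(0)$ and $M$ by finitely many operations. These are differentiation, multiplication by polynomials in $v$ and by smooth moments, integration along gyro-orbits, the inversion of $\Delta_\perp$ and $I+P$, and the operator $Q$. Each preserves $\cG$, so the initial values lie in $\cG$.

\textbf{Step 4.} The constraints. The charge moment of \eqref{two} is $\delta\p_t\sigma(f)+\nabla_\delta\cdot J(f)=0$. Its oscillating part gives $\Box(\delta\p_t\phi+\nabla_\delta\cdot A)=0$. Since $\Box$ is invertible, the gauge condition in \eqref{oscM} follows. Its mean part, with \eqref{mean} and $\dv j_0=0$, shows that $\sigma(\bar f)-\delta\dv\bar e$ is constant in time. So is $\dv\bar b$, and both vanish initially by \eqref{init}. This proves \eqref{meanM}. \qed

\section{Convergence rate}
We now prove Theorem \ref{T2}.

\textbf{Step 1.} Admissible data. Take the initial fields of $W^a$. Let $0\le\omega\le1$ be smooth, equal to $1$ for $|v|\le1$ and to $0$ for $|v|\ge2$. Put
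\[
F^{\rm in}=M+\omega(v/R)\,(F^a(0)-M),\qquad R^2=C_1|\ln\delta| .
\]
For large $C_1$, \eqref{Wa} gives $\|F^{\rm in}-F^a(0)\|_{3,k+12}\lesssim\delta^{N+1}$. Since the initial profiles lie in $\cG$, we have $|F^a(0)-M|\le C_p\delta M^p$ for every $p<1$. Take $p$ so close to $1$ that $M^{p-1}\lesssim\delta^{-1/2}$ on $|v|\le2R$. Then $F^{\rm in}\ge M/2$ for small $\delta$. Gauss's law holds up to a small error, which we remove by adding $c(x)M_s$ to one species, with $\|c\|_{H^3}\lesssim\delta^{N+1}$. This proves (i).

\textbf{Step 2.} Existence. Take any data as in (i), and let $w^0=0$. Let $w^{n+1}$ solve \eqref{lin} with $\hat w=w^n$, with $\Sigma=0$, with $S$ equal to minus the residual, and with data $W^{\rm in}-W^a(0)$. By Proposition \ref{Pap} and induction,
\[
\tn{w^n}_{3,k}\le C\delta^{N-11}\le\delta ,
\]
so \eqref{ball} holds at each step. The difference $d^n=w^{n+1}-w^n$ solves \eqref{lin} with zero data, $S=0$, and a flux $\Sigma$ that is bilinear in $d^{n-1}$ and $w^n$. By \eqref{A3},
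\begin{equation}\label{diff}
\|\Sigma\|_{0,7}\lesssim\delta^{-1}\|d^{n-1}\|_{0,5}\big(\|w^n\|_{2,8}+\|\nabla_v\tilde F^n\|_{2,7}\big).
\end{equation}
Lemma \ref{Llow} gives $\tn{d^n}_{0,5}\le C\delta^{N-14}\tn{d^{n-1}}_{0,5}$. Since $N\ge15$, the sequence converges for small $\delta$. Its limit satisfies $\tn w_{3,k}\le C\delta^{N-11}$, and $W=W^a+w$ solves the evolution equations in \eqref{VML}. The divergence constraints propagate, because charge is conserved and $\dv j_{\rm ext}=0$.

\textbf{Step 3.} Uniqueness and positivity. The difference between $W$ and another solution solves \eqref{lin} with $\hat w=w$. Its flux is bounded as in \eqref{diff}, with a last factor in $L^2(0,T)$. Lemma \ref{Llow} and Gronwall's inequality show that the difference vanishes. Next, $\cT F=0$. Apply \eqref{GRE}, with the weight $\jv^{-10}$, to the negative part of $F$. This part vanishes initially, and hence for all $t$.

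\textbf{Step 4.} The rate. By construction, $W^a$ differs from $(M+\delta f_0,\delta e_0,B_0+\delta b_0)$ by $\delta^2$ times a profile that is bounded in $\cS$. By Sobolev's inequality, $w=O(\delta^4)$ in the norm used in \eqref{rate}. Dividing by $\delta$ gives \eqref{rate}. \qed

\appendix
\section{Appendix}
We use a standard fact \cite[Lemma 3]{Guo02}: the matrix $a[M_s]$ is smooth, its eigenvalue in the direction of $v$ is comparable to $\jv^{-3}$, and its other two eigenvalues are comparable to $\jv^{-1}$.

\begin{lem}\label{LA}
For functions $G,f$ of $v$ and vectors $\zeta\in\R^3$,
\begin{gather}
|a[G]\zeta\cdot\zeta|\lesssim|G|_5\,a[M_s]\zeta\cdot\zeta,\label{A1}\\
|a[G]|+|\dv a[G]|+|\dv\dv a[G]|\lesssim|G|_2+H\quad\text{for some $H$ with }|H|_5\lesssim|G|_5,\label{A2}\\
\big|a[G]\nabla_vf\big|_k+\big|f\dv a[G]\big|_k\lesssim|G|_2\big(|f|_k+|\nabla_vf|_k\big).\label{A3}
\end{gather}
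For $f$ in a bounded subset of $\cS$ and all $\lambda,j$,
\begin{equation}\label{A4}
\big\|e^{\lambda\jv}M^{-1/2}\nabla_v^jQ(G,f)\big\|_{L^2_v}\lesssim\sum_{i\le j}|\nabla_v^iG|_2 .
\end{equation}
Finally, with $\mathfrak a_0=\sum_{s'}q_s^2q_{s'}^2m_s^{-2}a[M_{s'}]$ and a smooth bounded function $c_0$ that is radial in $v$,
\begin{equation}\label{A5}
M^{-1/2}Q_s(M,\sqrt Mg)=\nabla_v\cdot(\mathfrak a_0\nabla_vg)-c_0g .
\end{equation}
\end{lem}

\begin{proof}
Splitting the integral at $|v-v_*|=\jv/2$ gives $\int|G(v_*)||v-v_*|^{-1}dv_*\lesssim\jv^{-1}|G|_2$. The kernel of $a$ annihilates $v-v_*$, so $v$ may be replaced by $v_*$ in $a[|G|]v\cdot v$. Hence $a[|G|]v\cdot v\lesssim\jv^{-1}|G|_4$. These two bounds give \eqref{A1}.

We have $\dv\dv a[G]=-8\pi G$ and $|\dv a[G]|\le2|v|^{-2}*|G|$. So \eqref{A2} holds with $H=|G|+(|v|^{-2}1_{|v|<1})*|G|$. The Hardy-Littlewood-Sobolev inequality gives $\|\dv a[G]\|_{L^6}\lesssim|G|_0$. With $H^1_v\subset L^3_v$, this proves \eqref{A3}. The same bounds, applied to the non-divergence form of \eqref{Q}, prove \eqref{A4}.

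Since $\dv a[M_{s'}]=-(m_{s'}/\theta)\,a[M_{s'}]v$, we have $Q_s(M,f)=\nabla_v\cdot\big(M_s\mathfrak a_0\nabla_v(f/M_s)\big)$. This is \eqref{A5}, with $c_0=\frac{m_s^2}{4\theta^2}\mathfrak a_0v\cdot v-\frac{m_s}{2\theta}\dv(\mathfrak a_0v)$.
\end{proof}

\end{document}
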